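\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bb}{\mathbf{b}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{Property T and actions on trees in Grothendieck pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

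\begin{document}

\begin{abstract}
We construct finitely presented, residually finite groups $\Delta<\Gamma<\Delta'$ such that both inclusions induce isomorphisms of profinite completions, $\Delta$ and $\Delta'$ have Property T, and $\Gamma$ is a non-trivial free product with amalgamation. We also show that a residually finite group with Property T can have the same profinite completion as a finitely generated subgroup that splits over a free group of rank $2$ and has positive first $\ell^2$-Betti number.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The finite quotients of a finitely generated residually finite group $\Gamma$ are encoded in their inverse limit, the {\em profinite completion} $\widehat{\Gamma}$, and a property of such groups is called {\em profinite} if it depends only on $\widehat{\Gamma}$. Aka \cite{Aka} proved that Kazhdan's Property T is not profinite. Property T implies Serre's Property FA \cite{Wat}, and Cheetham-West, Lubotzky, Reid and Spitler \cite{CLRS} went further by finding pairs of finitely presented $S$-arithmetic groups with the same profinite completion, one with Property T and one without Property FA. A more demanding problem is to realise such a discrepancy in a {\em Grothendieck pair}, that is, a proper inclusion of finitely generated residually finite groups which induces an isomorphism of profinite completions. Bridson \cite{Br} did this for Property FA, and for the property $\Fix_d$ that every action by semisimple isometries on a complete CAT(0) space of dimension at most $d$ has a global fixed point. His groups do not have Property T. Our first result contains the main theorems of both \cite{CLRS} and \cite{Br}.

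\begin{theorem}
\label{main}
Let $\Lambda$ be a finitely presented, residually finite group and let $d\geq 1$. There are infinitely many triples $\Delta<\Gamma<\Delta'$ of finitely presented, residually finite groups containing $\Lambda$ such that:
\begin{enumerate}
\item the inclusions induce isomorphisms $\widehat{\Delta}\cong\widehat{\Gamma}\cong\widehat{\Delta'}$;
\item $\Delta$ and $\Delta'$ have Property T and Property $\Fix_d$;
\item $\Gamma$ is a non-trivial free product with amalgamation;
\item if $\Lambda$ is of type $F_\infty$, then so is $\Delta'$.
\end{enumerate}
\end{theorem}

Thus Property FA can be lost in either direction along a finitely presented Grothendieck pair, even when the group that has it is Kazhdan. Embeddings of finitely presented groups in finitely presented Kazhdan groups are known (see for example \cite{CK}); the point of the following consequence is that residual finiteness can be kept.

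\begin{corollary}
\label{embed}
Every finitely presented, residually finite group embeds in a finitely presented, residually finite group with Property T.
\end{corollary}

One can next ask how closely $\Gamma$ may resemble a free product. A residually finite group with the profinite completion of a Kazhdan group cannot split over a finite or abelian subgroup, and if it is finitely presented then its first $\ell^2$-Betti number $b_1^{(2)}$ vanishes (Proposition \ref{limits}). Our second result shows that both restrictions are sharp.

\begin{theorem}
\label{second}
For every $\beta>0$ there is a Grothendieck pair $\Gamma<\Delta$ such that:
\begin{enumerate}
\item $\Delta$ has Property T;
\item $\Gamma$ is a non-trivial free product amalgamated over a free group of rank $2$;
\item $b_1^{(2)}(\Gamma)>\beta$;
\item $\Gamma$ is acylindrically hyperbolic and has the Haagerup property, while $\Delta$ is not acylindrically hyperbolic.
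\end{enumerate}
\end{theorem}

Since $b_1^{(2)}$ vanishes for groups with Property T, we obtain the following.

\begin{corollary}
\label{l2}
Among finitely generated residually finite groups, neither the vanishing of the first $\ell^2$-Betti number nor acylindrical hyperbolicity is a profinite property.
\end{corollary}

\noindent Three remarks will place these results among earlier ones.

\begin{enumerate}
\item In Bridson's triples the outer groups have subgroups of finite index without Property FA, and the smallest group is only asserted to be finitely generated. More recently Fournier-Facio \cite{FF} built finitely generated Grothendieck pairs in which the larger group acts non-trivially on a tree, while the smaller has no loxodromic element in any action on a hyperbolic space and fixes a point in every action on a finite-dimensional CAT(0) cube complex. Kionke and Schesler \cite{KS} built pairs with exactly one amenable member. Neither of these theorems provides Property T or finite presentations.

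\item The first $\ell^2$-Betti number is a profinite invariant of finitely {\em presented} residually finite groups \cite[Corollary 3.3]{BCR}. Corollary \ref{l2} shows that this hypothesis, which is left tacit in \cite{CLRS}, cannot be dropped.

\item Theorem \ref{main} starts from the Grothendieck pairs of Bridson and Grunewald \cite{BG}. Its main new ingredient is Property T for certain groups of automorphisms of free products. We deduce this from the computer-assisted estimate of Kaluba, Kielak and Nowak \cite{KKN} for $\Aut(F_n)$, by an averaging argument in the spirit of theirs. In Theorem \ref{second}, keeping $b_1^{(2)}$ large by imposing only relations that are high powers is an idea we take from L\"uck and Osin \cite{LO}. Iterated virtually special quotients are used in \cite{FF}, and dimension counts are used to find Zariski-dense representations in \cite{LL}. Our construction of the Kazhdan group adapts the methods of Kassabov and Nikolov \cite{Kas,KN}.
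\end{enumerate}

\section{The groups}
\label{groups}

Fix $n\geq 7$ and a basis $x_1,\dots,x_n$ of the free group $F_n$. In this section $B$ denotes a finitely generated group that is non-trivial, freely indecomposable and not isomorphic to $\Z$. We define
$$\A(B)=\{\alpha\in\Aut(B*F_n) : \alpha|_B=\mathrm{id}\},\qquad \Delta(B)=(B*F_n)\rtimes\A(B).$$
The group $\A(B)$ contains $\Aut(F_n)$. For $b\in B$ it also contains the automorphism $\rho_{i,b}$ that sends $x_i$ to $x_ib$ and fixes the other $x_j$.

We use without comment that a homomorphism $H\to H'$ of finitely generated groups induces an isomorphism of profinite completions if and only if every homomorphism from $H$ to a finite group extends uniquely to $H'$. This property passes to finite direct products and free products.

\subsection{A presentation of $\A(B)$}
\label{presentation}

We need a presentation that is natural in $B$, and we read one off from the outer space of Guirardel and Levitt \cite{GL}.

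Let $\mathscr{C}$ be the following finite category. Its objects represent the isomorphism classes of finite connected based graphs $Y$ with first Betti number $n$, in which every vertex other than the base vertex has valence at least $3$. A morphism $f:Y\to Y'$ collapses a possibly empty forest and identifies the resulting based graph with $Y'$. Fix a maximal tree $\mathscr{T}$ in the graph formed by the objects and morphisms of $\mathscr{C}$.

Let $E(Y)$ be the set of oriented edges leaving the base vertex. The group $B^{E(Y)}$ acts on $B*\pi_1Y$ by {\em twists}, as follows. An element $\bb=(b_e)$ fixes $B$. If a loop $\gamma$ meets the base vertex only at its ends, leaving along $e$ and returning along the reverse of $e'$, then $\bb$ sends $\gamma$ to $b_e^{-1}\gamma b_{e'}$.

Given $f:Y\to Y'$ and $e\in E(Y')$, take the reduced path in $Y$ that starts at the base vertex, runs through the collapsed forest and ends by traversing $e$. Let $f^*e\in E(Y)$ be its first edge, and define $f_*:B^{E(Y)}\to B^{E(Y')}$ by $(f_*\bb)_e=b_{f^*e}$. The isomorphism $B*\pi_1Y\to B*\pi_1Y'$ induced by $f$ carries the twist $\bb$ to the twist $f_*\bb$.

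\begin{lemma}
\label{pres}
The group $\A(B)$ is the quotient of the free product of the groups $B^{E(Y)}$ and the free group on letters $t_f$, where $Y$ and $f$ run over the objects and morphisms of $\mathscr{C}$, by the relations
$$t_{f'f}=t_{f'}t_f,\qquad t_f\,\bb\, t_f^{-1}=f_*\bb,\qquad t_f=1\ \text{ for } f\in\mathscr{T}.$$
\end{lemma}

\begin{proof}
Let $\mathscr{C}(B)$ be the category with the same objects as $\mathscr{C}$, whose morphisms $Y\to Y'$ are the pairs $(\bb,f)$ with $\bb\in B^{E(Y')}$, composed by the rule $(\bb',f')(\bb,f)=(\bb'f'_*(\bb),f'f)$. The displayed presentation is the standard one for the fundamental group of $\mathscr{C}(B)$. A morphism $(\bb,f)$ induces an isomorphism $B*\pi_1Y\to B*\pi_1Y'$, namely $f$ followed by the twist $\bb$. Call an isomorphism $B*\pi_1Y\to B*F_n$ a {\em marking} of $Y$ if it is the identity on $B$. The marked graphs, with the morphisms that respect markings, form a regular covering $\widetilde{\mathscr{C}}$ of $\mathscr{C}(B)$ with deck group $\A(B)$. It suffices to show that $\widetilde{\mathscr{C}}$ is contractible.

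Consider the minimal simplicial $(B*F_n)$-trees with trivial edge stabilisers, whose non-trivial vertex stabilisers are the conjugates of $B$, and whose other vertices have valence at least $3$. Their equivariant isomorphism classes are ordered by equivariant collapse. This poset is the spine of the outer space of $B*F_n$, and it is contractible \cite[\S4]{GL}.

By Bass--Serre theory, a marked graph amounts to such a tree, an identification of its quotient with $Y$, and a choice, for each $e\in E(Y)$, of a lift of $e$ at the vertex fixed by $B$. Twists permute these choices simply transitively. An equivariant collapse map between two of the trees is unique when it exists. Hence there is exactly one morphism between two marked graphs if the first tree collapses to the second, and there is none otherwise. So $\widetilde{\mathscr{C}}$ is equivalent to the poset.
\end{proof}

If $P<A$, then an element of $\A(P)$ extends to $A*F_n=A*_P(P*F_n)$ by the identity on $A$. This embeds $\A(P)$ in $\A(A)$.

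\begin{proposition}
\label{functor}
\begin{enumerate}
\item $\A(B)$ is generated by $\Aut(F_n)$ and the $\rho_{1,b}$, $b\in B$.
\item If $B$ is finitely presented, or of type $F_\infty$, then so is $\A(B)$.
\item If $P<A$ is a Grothendieck pair of groups satisfying our hypotheses on $B$, then $\A(P)\to\A(A)$ induces an isomorphism of profinite completions.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take the standard marking of the rose and propagate it along $\mathscr{T}$. Every $t_f$ then lies in $\Aut(F_n)$. Every $Y$ collapses to the rose, so each $B^{E(Y)}$ is conjugate under $\Aut(F_n)$ into the twist group of the rose. The latter is generated by $\Aut(F_n)$-conjugates of the $\rho_{1,b}$.

(2) The category $\mathscr{C}$ is finite, and the second relation is needed only for generators $\bb$. This gives finite presentability. The action of $\A(B)$ on the spine has finitely many orbits of cells, and each stabiliser has some $B^{E(Y)}$ as a subgroup of finite index. Brown's criterion \cite{Brown} therefore gives the statement about $F_\infty$.

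(3) The embedding is the map of presentations induced by $P\to A$. A homomorphism from $\A(P)$ to a finite group $Q$ consists of homomorphisms $\phi_Y:P^{E(Y)}\to Q$ and elements $q_f\in Q$ satisfying the relations. Each $\phi_Y$ extends uniquely to $A^{E(Y)}$. The homomorphisms $q_f\phi_Y(\cdot)q_f^{-1}$ and $\phi_{Y'}f_*$ agree on $P^{E(Y)}$, so by uniqueness they agree on $A^{E(Y)}$. Thus the given homomorphism extends uniquely to $\A(A)$.
\end{proof}

\subsection{Property T}
\label{T}

Given a unitary representation of a group $L$, write $\Pi_L$ for the orthogonal projection onto the invariant vectors. Say that a finite set $S\subset L$ {\em controls $L$ with constant $D\geq1$} if
$$\|v-\Pi_Lv\|\leq D\max_{s\in S}\|sv-v\|$$
for every vector $v$ in every unitary representation of $L$. If such $S$ and $D$ exist, then $L$ has Property T.

Let $\SAut(F_n)$ be the subgroup of index $2$ in $\Aut(F_n)$ generated by the Nielsen transvections $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$. It is proved in \cite{KKN} that, for $n\geq7$, its Kazhdan constant with respect to these generators is at least a fixed positive multiple of $1/\sqrt n$. In other words, the transvections control $\SAut(F_n)$ with constant $D_0\sqrt n$, where $D_0\geq1$ does not depend on $n$. The next lemma exploits the fact that this is much smaller than $n$.

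\begin{lemma}
\label{step}
Let $L'=\langle L,g_1,\dots,g_n\rangle$, where $S$ controls $L$ with constant $D$ and $n\geq16D$. Suppose that:
\begin{enumerate}
\item[(a)] every $g_i$, and every $g_ig_j$ with $i\neq j$, is conjugate to $g_1$ by an element of $L$;
\item[(b)] each $s\in S$ commutes with all but at most two of the $g_i$.
\end{enumerate}
Then $S\cup\{g_1\}$ controls $L'$ with constant $7D$.
\end{lemma}

\begin{proof}
Fix a unitary representation of $L'$, and let $T$ be the operator $\Pi_L(2-g_1-g_1^{-1})$ on the space of $L$-invariant vectors. For $\xi$ in this space put $t=\|\xi-g_1\xi\|$. Then $\langle T\xi,\xi\rangle=t^2$, so $T$ is positive and its kernel is the space of $L'$-invariant vectors. Put
$$u_i=\xi-g_i^{-1}\xi,\qquad v_i=\xi-g_i\xi,\qquad \bar u=\frac1n\sum_iu_i,\qquad \bar v=\frac1n\sum_iv_i,\qquad w=\bar u+\bar v.$$
By (a), we have $\Pi_Lw=T\xi$ and $\|u_i\|=\|v_i\|=t$. For $i\neq j$ we also have $\|u_i-v_j\|=\|g_ig_j\xi-\xi\|=t$, so $\mathrm{Re}\langle u_i,v_j\rangle=t^2/2$. Therefore
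$$\|w\|^2\geq4\,\mathrm{Re}\langle\bar u,\bar v\rangle\geq4\Big(\frac{n-1}{2n}-\frac1n\Big)t^2\geq t^2.$$
By (b), each $s\in S$ fixes $u_i+v_i$ for all but two values of $i$, so $\|sw-w\|\leq8t/n$. Hence $\|w-\Pi_Lw\|\leq8Dt/n\leq t/2$, and so $\|T\xi\|\geq t/2$.

We have shown that $T^2\geq T/4$. The spectrum of $T$ thus misses $(0,1/4)$, which gives
$$\|\xi-\Pi_{L'}\xi\|\leq2\|\xi-g_1\xi\|.$$
Now let $v$ be any vector that is moved at most $\delta$ by each element of $S\cup\{g_1\}$, and take $\xi=\Pi_Lv$. Then $\|v-\xi\|\leq D\delta$ and $\|\xi-g_1\xi\|\leq(1+2D)\delta$. It follows that $\|v-\Pi_{L'}v\|\leq(5D+2)\delta\leq7D\delta$.
\end{proof}

There are two kinds of family in $\Delta(B)$ to which the lemma will be applied.

\begin{lemma}
\label{conj}
Let $(g_i)$ be either $(x_1,\dots,x_n)$ or $(\rho_{1,b},\dots,\rho_{n,b})$ for some $b\in B$. Then condition {\rm (a)} holds for $L=\SAut(F_n)$.
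\end{lemma}

\begin{proof}
In the first case all of the elements in question are primitive in $F_n$. In the second case each of them multiplies one member of some basis of $F_n$ on the right by $b$ and fixes the other members. For $\rho_{i,b}\rho_{j,b}$, this basis is obtained from the standard one by replacing $x_j$ with $x_jx_i^{-1}$. In both cases a change of basis provides the conjugating element, and its determinant can be corrected by inverting another member of the basis.
\end{proof}

For $I\subset\{1,\dots,n\}$, let $\A_I$ be the subgroup of $\A(B)$ generated by the automorphism group of $\langle x_i:i\in I\rangle$ and the $\rho_{i,b}$ with $i\in I$, $b\in B$. It commutes with $x_j$ for $j\notin I$, and with $\A_J$ for $J$ disjoint from $I$.

\begin{proposition}
\label{propT}
If $B$ is generated by $k$ elements and $\sqrt n\geq16\cdot7^kD_0$, then $\Delta(B)$ has Property T.
\end{proposition}

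\begin{proof}
Let $b_1,\dots,b_k$ generate $B$. Starting from $\SAut(F_n)$ and its transvections, apply Lemma \ref{step} to the families $(\rho_{i,b_1}),\dots,(\rho_{i,b_k})$ in turn, and finally to $(x_i)$. Condition (a) holds by Lemma \ref{conj}. Condition (b) holds because, before each step, every member of the controlling set lies in some $\A_I$ with $|I|\leq2$. The constant before each step is at most $7^kD_0\sqrt n\leq n/16$.

The resulting group $L$ has Property T. It contains $F_n$ and each $b=x_1^{-1}\rho_{1,b}(x_1)$. It is normalised by the involution that inverts $x_n$, and by Proposition \ref{functor}(1) the two together generate $\Delta(B)$. So $L$ has index at most $2$ in $\Delta(B)$.
\end{proof}

\subsection{Property $\Fix_d$}

We use two facts about a complete CAT(0) space of dimension at most $d$. The first is Helly's theorem: finitely many closed convex sets have a common point if any $d+1$ of them do (see \cite{Iv}). The second is \cite[Theorem 5.4]{Br}: if a group acting by semisimple isometries contains $H_0\times\dots\times H_d$, where the $H_i$ are conjugate, finitely generated and have finite abelianisation, then this product fixes a point.

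\begin{proposition}
\label{propFix}
If $n\geq2(d+1)^2$, then $\Delta(B)$ has Property $\Fix_d$.
\end{proposition}

\begin{proof}
Consider a semisimple action on such a space. Choose finitely many generators of $\A(B)$, each lying in some $\A_I$ with $|I|\leq2$. Any $d+1$ of them lie in some $\A_I$ with $|I|=2d+2$. This group is finitely generated, and it has finite abelianisation because $\rho_{i,b}$, $\rho_{j,b}$ and $\rho_{i,b}\rho_{j,b}$ are conjugate in it. It is a factor in a direct product of $d+1$ of its conjugates, so it fixes a point. By Helly's theorem, $\A(B)$ fixes a point $o$.

Let $t=\dist(o,x_1o)$. For $J\subset\{1,\dots,n\}$, the circumradius of $\{x_jo:j\in J\}$ depends only on $|J|$, since $\A(B)$ contains the permutations of the basis. By Helly's theorem applied to balls, it is the same for all $J$ with $|J|\geq d+1$. By uniqueness of circumcentres, all of these sets have the same circumcentre $c$. Each of our generators fixes one of these sets pointwise, so $\A(B)$ fixes $c$.

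For $j\neq1$ the element $x_1^{-1}x_j$ is primitive, so $o$, $x_1o$ and $x_jo$ are at mutual distance $t$. The midpoint of $[o,x_1o]$ is therefore within $\theta t$ of every $x_jo$, where $\theta=\sqrt3/2$. Hence $\dist(c,x_1o)\leq\theta t$. Applying the automorphism that inverts $x_1$ gives $\dist(x_1c,o)\leq\theta t$ as well.

The midpoint $o'$ of $[o,c]$ is fixed by $\A(B)$. It satisfies $\dist(o,o')\leq t$ and, by convexity, $\dist(o',x_1o')\leq\theta t$. Iterating, we obtain a Cauchy sequence whose limit is fixed by $\A(B)$ and $x_1$, and these generate $\Delta(B)$.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}
\label{finish}

We may assume that $\Lambda\neq1$. By \cite{BG} there is a Grothendieck pair $P_0<H\times H$ with $H$ hyperbolic and $P_0$ finitely presented. Put $P=P_0\times\Lambda$ and $A=H\times H\times\Lambda$. Then $P<A$ is a Grothendieck pair of finitely presented groups. Both are direct products of non-trivial groups, so they satisfy the hypotheses of \S\ref{groups}. For $n$ large enough that Propositions \ref{propT} and \ref{propFix} apply to both $P$ and $A$, define
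\begin{align*}
\Delta&=(P*F_n)\rtimes\A(P),\\
\Gamma&=(A*F_n)\rtimes\A(P),\\
\Delta'&=(A*F_n)\rtimes\A(A).
\end{align*}
These groups contain $\Lambda$, and statement (2) holds by the choice of $n$. Proposition \ref{functor}(2) shows that they are finitely presented and gives statement (4).

The groups $P*F_n$ and $A*F_n$ are finitely generated and residually finite, so their automorphism groups are residually finite \cite{Bau}. If $N$ is finitely generated, then $\widehat{N\rtimes K}=\widehat N\rtimes\widehat K$ for every semidirect product, because each subgroup of finite index in $N$ contains a characteristic one. Hence the three groups are residually finite. Statement (1) follows from the same formula, since $P*F_n\to A*F_n$ and $\A(P)\to\A(A)$ both induce isomorphisms of profinite completions.

The group $\A(P)$ preserves the decomposition $A*F_n=A*_P(P*F_n)$ and centralises $A$. Consequently
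$$\Gamma=\big(A\times\A(P)\big)*_{P\times\A(P)}\Delta .$$
This splitting is non-trivial because $P\neq A$ and $P\neq P*F_n$, which proves (3).

It remains to see that varying $n$ gives infinitely many triples. Suppose that a homomorphism from $\Delta$ kills the group $\mathrm{Alt}(n)$ of even permutations of the basis. Then the transvections $x_i\mapsto x_ix_j$ all have the same image. This image is trivial, since each of them is a commutator of two others or their inverses. The same holds for the left transvections, so $\SAut(F_n)$ is killed. By Lemma \ref{conj}, so are the $x_i$ and the $\rho_{i,b}$, and the image of $\Delta$ has order at most $2$. Thus the smallest finite quotient of $\Delta$ of order greater than $2$ has order at least $n!/2$, and infinitely many different profinite completions occur. \qed

\section{The second pair of groups}
\label{groups2}

Let $X=X_1\cup X_2$ be a finite alphabet with $|X|>\beta+2$, where $X_1\cap X_2=Z=\{y,z\}$ and neither $X_i$ equals $Z$. Write $F(X')$ for the free group on $X'\subset X$, and put $F=F(X)$.

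\subsection{Small cancellation presentations}

Call a finite or infinite sequence $\cR=(r_1^{\ell_1},r_2^{\ell_2},\dots)$ {\em admissible} if:
\begin{itemize}
\item each $r_j$ is a positive word in $X_1$ or in $X_2$ that involves a letter outside $Z$;
\item each $\ell_j$ is a prime greater than $12\cdot2^j$, so that $\sum_j1/\ell_j<1/12$;
\item $\cR$ satisfies the $C'(1/6)$ condition.
\end{itemize}
Put $G(\cR)=\langle X\mid\cR\rangle$, and let $C$ be its subgroup generated by $Z$.

We need two facts about $C'(1/6)$ presentations. By Greendlinger's Lemma \cite[Chapter V]{LS}, a non-empty reduced word representing $1$ contains more than half of a cyclic conjugate of a relator or its inverse. A finite $C'(1/6)$ presentation defines a hyperbolic group which is residually finite, by Wise \cite{Wise} and Agol \cite{Agol}.

\begin{lemma}
\label{structure}
Let $\cR$ be admissible and let $G=G(\cR)$. Then $C$ is free of rank $2$, the group $G$ is a non-trivial amalgam $G_1*_CG_2$, and $r_j$ has order $\ell_j$ in $G$. If $\cR$ is finite, every non-trivial conjugacy class of $G$ is infinite.
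\end{lemma}

\begin{proof}
Let $G_i$ be the group presented by $X_i$ and the relators written in $X_i$. Any half of a relator has at least two letters outside $Z^{\pm1}$. So a non-empty reduced word with at most one such letter is non-trivial in $G_i$. Thus $Z$ freely generates a proper subgroup of each $G_i$, and the presentation of $G$ exhibits the amalgam. The word $r_j$ is shorter than half of $r_j^{\ell_j}$, and it shares only pieces with the other relators. Hence $r_j\neq1$ in $G$, and its order is the prime $\ell_j$.

If $\cR$ is finite then $G$ is non-elementary hyperbolic, so its elements with finite conjugacy class form a finite normal subgroup. This subgroup acts trivially on the Bass--Serre tree, so it lies in $C$ and is trivial.
\end{proof}

\begin{lemma}
\label{add}
Let $\cR$ be finite and admissible, let $\psi:F\to Q$ be a homomorphism to a finite group, and let $g\in F(X_1)\cup F(X_2)$. There is a word $r$ with $\psi(r)=\psi(g)$ such that $\cR$ followed by $r^\ell$ is admissible for all sufficiently large primes $\ell$.
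\end{lemma}

\begin{proof}
Say $g\in F(X_i)$. Since $Q$ is finite, some positive word $a_1\cdots a_k$ in $X_i$ that involves a letter outside $Z$ has the same image as $g$. Let $M$ be a multiple of $|Q|$ exceeding every $|r_j|$, and put $r=a_1z^Ma_2z^M\cdots a_kz^M$.

A common subword of powers of $r$ and $r_j$ cannot contain $z^M$, so it has at most one letter other than $z$. Its length is therefore less than $2|r_j|$, which is less than one sixth of the length of either relator. Pieces between distinct cyclic conjugates of $r^\ell$ are shorter than $r$. As all relators are positive, there are no other new pieces.
\end{proof}

\begin{lemma}
\label{finitequot}
Let $\cR$ be finite and admissible, and let $\Omega\subset G(\cR)\smallsetminus\{1\}$ be finite. There is a finite quotient of $G(\cR)$ onto which $C$ surjects and in which no element of $\Omega$ is trivial.
\end{lemma}

\begin{proof}
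List the letters outside $Z$ as $a_1,\dots,a_p$. For a large integer $M$, add to $\cR$ the relators
$$s_i=a_i\prod_{t=1}^{20}yz^{M+20i+t}\qquad(1\leq i\leq p).$$
A piece among the $s_i$ contains no $a_i$ and at most one $y$, so its length is at most $2M+40p+41$, whereas $|s_i|>20M$. A piece between $s_i$ and $r_j^{\ell_j}$ has at most one letter outside $Z$, so its length is less than $2|r_j|$. Hence for large $M$ we get a finite $C'(1/6)$ presentation. The group it defines is residually finite and is generated by $Z$.

A shortest word representing an element of $\Omega$ in $G(\cR)$ does not contain more than half of a relator from $\cR$. For large $M$ it is too short to contain half of any $s_i$. So the elements of $\Omega$ survive in the new group, and hence in one of its finite quotients.
\end{proof}

\subsection{Finite simple quotients}

\begin{proposition}
\label{simple}
Let $\cR$ be finite and admissible, let $G=G(\cR)$, and let $\Omega\subset G\smallsetminus\{1\}$ be finite. There is a positive integer $m$, greater than every $\ell_j/2$, with the following property. For infinitely many primes $q$ there is a homomorphism $G\to\PSL(3m,\F_q)$ that is surjective on $C$ and kills no element of $\Omega$.
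\end{proposition}

\begin{proof}
Enlarge $\Omega$ so that it contains all non-trivial powers of the $r_j$. By Lemmas \ref{structure} and \ref{finitequot}, there is a finite quotient $K$ of $G$, onto which $C$ surjects, in which the conjugacy class $g^K$ of each $g\in\Omega$ has more than $|\Omega|$ elements. Summing over the irreducible characters of $K$, the orthogonality relations give
$$\sum_\chi\frac{\chi(1)^2}{|K|}\sum_{g\in\Omega}\frac{|\chi(g)|^2}{\chi(1)^2}=\sum_{g\in\Omega}\frac1{|g^K|}<1.$$
The weights $\chi(1)^2/|K|$ add up to $1$. So $K$ has an irreducible complex representation $W$, of dimension $m$ say, whose character satisfies $\sum_{g\in\Omega}|\chi(g)|^2<m^2$. In particular no element of $\Omega$ acts as a scalar. The centraliser of $r_j$ in $\GL(W)$ has dimension
$$\frac1{\ell_j}\sum_{t=0}^{\ell_j-1}|\chi(r_j^t)|^2<\frac{2m^2}{\ell_j}.$$
This dimension is at least $m$, so $m>\ell_j/2$.

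Let $N=3m$ and let $\sigma_0:G\to\GL(N,\C)$ be the representation $W\oplus W\oplus W$. Inside $\mathrm{Hom}(F,\GL(N,\C))=\GL(N,\C)^X$, let $V$ be the variety of those $\sigma$ for which every $\sigma(r_j)$ is conjugate to $\sigma_0(r_j)$. All such $\sigma$ factor through $G$. The conjugacy class of $\sigma_0(r_j)$ is a smooth closed subvariety of codimension less than $2N^2/\ell_j$. Hence an irreducible component $V_0$ of $V$ through $\sigma_0$ has codimension less than $N^2/6$ in $\GL(N,\C)^X$. We claim that each of the following conditions confines $\sigma$ to a proper closed subvariety of $V_0$.

(i) {\em A given element of $\Omega$ acts as a scalar.} This is a closed condition, and it fails at $\sigma_0$.

(ii) {\em The group $\sigma(C)$ preserves a subspace of a given dimension $k$, where $0<k<N$.} This is a closed condition, and in $\GL(N,\C)^X$ it has codimension at least $k(N-k)$. If $k$ is $m$ or $2m$, then $k(N-k)=2N^2/9>N^2/6$. For all other $k$ the condition fails at $\sigma_0$, because $C$ acts irreducibly on $W$.

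(iii) {\em The group $\sigma(C)$ is conjugate into a given irreducible reductive subgroup $U$ that does not contain $\SL(N,\C)$.} Here $\dim U\leq N(N+1)/2+1$. Indeed, if the identity component of $U$ is reducible, then $\dim U\leq N^2/2$ by Clifford's theorem, and otherwise the bound follows from Dynkin's list of the maximal connected subgroups of $\SL(N,\C)$ \cite{Dyn}. The pairs $(\sigma(y),\sigma(z))$ in question form a constructible set of dimension at most $N^2+\dim U$. So the condition has codimension at least $N(N-1)/2-1>N^2/6$.

This proves the claim. There are only countably many conjugacy classes of reductive subgroups of $\GL(N,\C)$, and $V_0$ is not a countable union of proper closed subvarieties. So some $\sigma\in V_0$ satisfies none of the conditions. An irreducible linear group has reductive Zariski closure, so the closure of $\sigma(C)$ contains $\SL(N,\C)$. Rescaling the images of the generators gives a homomorphism $\tau:F\to\SL(N,\C)$ which sends the relators to scalars, sends words representing $\Omega$ to non-scalars, and is Zariski dense on $F(Z)$.

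A subgroup of $\SL(N,\C)$ is Zariski dense as soon as it is irreducible on $\mathfrak{sl}_N$ and has more elements than Jordan's theorem allows a finite such group. This is witnessed by finitely many inequations in the matrix entries. We may therefore specialise the entries of $\tau$ into a number field while keeping all three properties. By the Strong Approximation Theorem \cite{Wei,Nori}, reduction modulo all but finitely many primes of degree one then maps $\tau(F(Z))$ onto $\SL(N,\F_q)$. The words representing $\Omega$ remain non-scalar modulo almost all primes. Passing to $\PSL(N,\F_q)$ finishes the proof.
\end{proof}

\subsection{The group $\Gamma$}
\label{Gamma}

List the homomorphisms from $F$ onto finite groups, up to isomorphism, as $\phi_1,\phi_2,\dots$. We build an admissible sequence $\cR$, with initial segments $\cR_i$ of length $i$, together with homomorphisms $\theta_i:F\to S_i=\PSL(3m_i,\F_{q_i})$. Each $\theta_i$ will kill all of $\cR$ and be surjective on $F(Z)$.

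Suppose that $\cR_{i-1}$ and $\theta_1,\dots,\theta_{i-1}$ have been chosen. Apply Proposition \ref{simple} to $\cR_{i-1}$ and the set of non-trivial elements of $G(\cR_{i-1})$ of length at most $i$. This gives $\theta_i$, and we take $q_i$ larger than $3$ and than the orders of the earlier $S_j$. The $S_j$ are pairwise non-isomorphic non-abelian simple groups, so $\Theta_i=(\theta_1,\dots,\theta_i)$ maps $F(Z)$ onto $S_1\times\dots\times S_i$.

For $x\in X$ choose $c_x\in F(Z)$ with $\Theta_i(c_x)=\Theta_i(x)$. The kernel of $\Theta_i$ is normally generated by its intersection with $F(Z)$ and the elements $xc_x^{-1}$. Therefore, if $\phi_i$ does not factor through $\Theta_i$, there is $g\in F(X_1)\cup F(X_2)$ with $\Theta_i(g)=1$ and $\phi_i(g)\neq1$. If $\phi_i$ does factor through $\Theta_i$, put $g=1$. Apply Lemma \ref{add} to $g$ and $\psi=(\Theta_i,\phi_i)$ to get the next relator $r_i^{\ell_i}$, choosing the prime $\ell_i$ larger than $|\phi_i(F)|$. Then $\Theta_i$ kills this relator, and $\phi_i$ kills it only if $\phi_i$ factors through $\Theta_i$.

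Define $\Gamma=G(\cR)$ and $\mathbf S=\prod_iS_i$. Note that $m_i\to\infty$, since $m_i>\ell_{i-1}/2$.

\begin{lemma}
\label{Gammahat}
The maps $\theta_i$ embed $\Gamma$ in $\mathbf S$ and identify $\widehat\Gamma$ with $\mathbf S$.
\end{lemma}

\begin{proof}
A word of length at most $i$ that is non-trivial in $\Gamma$ is non-trivial in $G(\cR_{i-1})$, so it survives under $\theta_i$. The image of $\Gamma$ is dense because each $\Theta_i$ is onto. Every finite quotient of $\Gamma$ is given by some $\phi_i$. This $\phi_i$ kills $r_i^{\ell_i}$, so it factors through $\Theta_i$.
\end{proof}

\subsection{The group $\Delta$}

For a ring $R$, let $\EL(3,R)$ be the group generated by the elementary matrices $e_{ab}(r)$. Ershov and Jaikin-Zapirain \cite{EJ} proved that it has Property T whenever $R$ is a finitely generated associative ring with $1$.

\begin{proposition}
\label{overgroup}
There is a group $\Delta<\mathbf S$ with Property T that contains $\Gamma$ and $\bigoplus_iS_i$, and whose inclusion identifies $\widehat\Delta$ with $\mathbf S$.
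\end{proposition}

\begin{proof}
Let $M_i=\mathrm{M}(m_i,\F_{q_i})$ and $\mathbf M=\prod_iM_i$. Every element of $\SL(3m_i,\F_{q_i})$ is a product of a bounded number of elementary $3\times3$ matrices over $M_i$, with a bound independent of $i$ (cf.\ \cite{Kas}). Indeed, $M_i$ has stable rank one, so boundedly many elementary operations reduce the element to $\mathrm{diag}(h,1,1)$. The matrix $h$ has determinant $1$, so it is a commutator \cite{Th}, and Whitehead's lemma applies. It follows that $\EL(3,\mathbf M)=\prod_i\SL(3m_i,\F_{q_i})$. Hence there is a finitely generated subring $R\subset\mathbf M$ such that the image $\Delta$ of $\EL(3,R)$ in $\mathbf S$ contains $\Gamma$. This group has Property T, and we are free to enlarge $R$ by finitely many elements.

Adjoin $u^{\pm1}$, $f$ and $e$, whose coordinates in $M_i$ are as follows. The coordinate of $u$ is the permutation matrix of the standard $m_i$-cycle, and that of $f$ is a diagonal matrix unit. The coordinate of $e$ is the diagonal matrix whose entries are the first $m_i$ letters of a fixed cube-free infinite word in $\{0,1\}$, such as the Thue--Morse word. Thanks to $u$ and $f$, the ring $R$ maps onto every $M_i$. Put $e_t=u^teu^{-t}$ and
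$$\pi_k=\prod_{t=0}^{5k-1}\big(1-(e_t-e_{t+k})^2\big)\in R\qquad(k\geq1).$$
The $i$th coordinate of $\pi_k$ is a diagonal idempotent. It records the positions from which the diagonal of $e$, read cyclically for $6k$ letters, has period $k$. If $m_i\geq6k$, such a stretch would contain a cube in our infinite word. So $\pi_k$ has only finitely many non-zero coordinates.

The $i$th coordinate of $\pi_{m_i}$ is $1$. As the primes $q_j$ are distinct, some integer multiple of $\pi_{m_i}$ is the identity element $\epsilon_i$ of $M_i$. Thus $R\supset\bigoplus_iM_i$ and $\Delta\supset\bigoplus_iS_i$. In particular $\Delta$ is dense in $\mathbf S$.

Let $\phi$ be a homomorphism from $\Delta$ to a finite group. By the commutator relations among elementary matrices, $I=\{r\in R:\phi(e_{ab}(r))=1\}$ does not depend on $a\neq b$ and is an ideal of finite index. If $k$ is the order of $u$ modulo $I$, then $1-\pi_k\in I$. Choose $s$ so that $\epsilon=\epsilon_1+\dots+\epsilon_s$ satisfies $\epsilon\pi_k=\pi_k$. Then $1-\epsilon=(1-\epsilon)(1-\pi_k)\in I$. Now $\Delta$ is the direct product of $S_1\times\dots\times S_s$ and the image of $\EL(3,(1-\epsilon)R)$, and $\phi$ kills the second factor. So $\phi$ factors through the projection to $S_1\times\dots\times S_s$.
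\end{proof}

\section{Completing the proof of Theorem \ref{second}}
\label{finish2}

By Lemma \ref{Gammahat} and Proposition \ref{overgroup}, the groups $\Gamma<\Delta$ are finitely generated and residually finite, the inclusion induces an isomorphism of profinite completions, and (1) holds. Statement (2) is part of Lemma \ref{structure}, and it shows that $\Gamma\neq\Delta$.

For (3) we use the standard count of cocycles (cf.\ \cite{PT}). Since $\Gamma$ is infinite and finitely generated, $b_1^{(2)}(\Gamma)=\dim_\Gamma Z^1(\Gamma,\ell^2\Gamma)-1$. The cocycles $c:F\to\ell^2\Gamma$ form the Hilbert module $(\ell^2\Gamma)^X$. Such a cocycle descends to $\Gamma$ if and only if $p_jc(r_j)=0$ for every $j$, where $p_j=\frac1{\ell_j}\sum_{t=0}^{\ell_j-1}r_j^t$. As $r_j$ has order $\ell_j$, the operator $p_j$ is a projection of trace $1/\ell_j$. So the $j$th condition has codimension at most $1/\ell_j$, and
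$$b_1^{(2)}(\Gamma)\geq|X|-1-\sum_j\frac1{\ell_j}>\beta.$$

Finally, $\Gamma$ has a $C'(1/6)$ presentation and is not virtually cyclic. It therefore has the Haagerup property \cite{AO} and is acylindrically hyperbolic \cite{GS}. The group $\Delta$ has the infinite locally finite normal subgroup $\bigoplus_iS_i$, so it is not acylindrically hyperbolic \cite{Os}. This proves (4). \qed

\section{Final remarks}
\label{final}

In Theorem \ref{second}, the edge group cannot be made cyclic and $\Gamma$ cannot be made finitely presented. This follows by standard arguments, which we include for completeness.

\begin{proposition}
\label{limits}
Let $\Gamma$ be a finitely generated residually finite group with the same profinite completion as a group with Property T. Then $\Gamma$ does not split non-trivially over a finite or abelian subgroup. If $\Gamma$ is finitely presented, then $b_1^{(2)}(\Gamma)=0$.
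\end{proposition}

\begin{proof}
Every subgroup of finite index in $\Gamma$ has finite abelianisation, since this can be read from $\widehat\Gamma$. The last assertion therefore follows from L\"uck's approximation theorem \cite{Lu}, and $\Gamma$ is not an HNN extension.

Suppose that $\Gamma=\Gamma_1*_C\Gamma_2$ is a non-trivial amalgam with $C$ finite or abelian. For each $i$ there is a finite quotient of $\Gamma$ in which $C$ has smaller image than $\Gamma_i$. If $C$ is finite or $\Gamma_i$ is non-abelian, this follows from residual finiteness. If $\Gamma_i$ is abelian, it holds because $\Gamma_i/C$ is a non-trivial finitely generated abelian quotient of $\Gamma$. Using the product of these two quotients, we can map $\Gamma$ onto a non-trivial amalgam of finite groups. Such an amalgam is infinite and virtually free, which is a contradiction.
\end{proof}

Proposition \ref{limits} says nothing when Property T is weakened to Property FA. Our results do not decide whether being a free product is a profinite property, a question raised in \cite[Question 3]{GJZ} and recalled in \cite{CLRS}; see \cite{JSZ} for recent work on it. In particular we leave the following open.

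\begin{question}
Can a finitely generated, residually finite group with Property FA have the same profinite completion as a non-trivial free product of residually finite groups?
\end{question}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{Aka} M. Aka, {\em Profinite completions and Kazhdan's property (T)}, Groups Geom. Dyn. {\bf 6} (2012), 221--229.

\bibitem{AO} G. Arzhantseva and D. Osajda, {\em Infinitely presented small cancellation groups have the Haagerup property}, J. Topol. Anal. {\bf 7} (2015), 389--406.

\bibitem{Bau} G. Baumslag, {\em Automorphism groups of residually finite groups}, J. London Math. Soc. {\bf 38} (1963), 117--118.

\bibitem{Br} M. R. Bridson, {\em Profinite isomorphisms and fixed-point properties}, arXiv:2304.02357.

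\bibitem{BCR} M. R. Bridson, M. D. E. Conder and A. W. Reid, {\em Determining Fuchsian groups by their finite quotients}, Israel J. Math. {\bf 214} (2016), 1--41.

\bibitem{BG} M. R. Bridson and F. J. Grunewald, {\em Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. {\bf 160} (2004), 359--373.

\bibitem{Brown} K. S. Brown, {\em Finiteness properties of groups}, J. Pure Appl. Algebra {\bf 44} (1987), 45--75.

\bibitem{CK} I. Chatterji and M. Kassabov, {\em Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.

\bibitem{CLRS} T. Cheetham-West, A. Lubotzky, A. W. Reid and R. Spitler, {\em Property FA is not a profinite property}, arXiv:2212.08207.

\bibitem{Dyn} E. B. Dynkin, {\em Maximal subgroups of the classical groups}, Amer. Math. Soc. Transl. (2) {\bf 6} (1957), 245--378.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, {\em Property (T) for noncommutative universal lattices}, Invent. Math. {\bf 179} (2010), 303--347.

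\bibitem{FF} F. Fournier-Facio, {\em Profinite isomorphisms, stable commutator length, and fixed point properties}, arXiv:2603.12095.

\bibitem{GJZ} A. Garrido and A. Jaikin-Zapirain, {\em Free factors and profinite completions}, Int. Math. Res. Not. (2023).

\bibitem{GS} D. Gruber and A. Sisto, {\em Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier {\bf 68} (2018), 2501--2552.

\bibitem{GL} V. Guirardel and G. Levitt, {\em The outer space of a free product}, Proc. London Math. Soc. {\bf 94} (2007), 695--714.

\bibitem{Iv} S. Ivanov, {\em On Helly's theorem in geodesic spaces}, Electron. Res. Announc. Math. Sci. {\bf 21} (2014), 109--112.

\bibitem{JSZ} A. Jaikin-Zapirain, H. Souza and P. Zalesski, {\em Profinite detection of free products and free factors}, arXiv:2603.16674.

\bibitem{KKN} M. Kaluba, D. Kielak and P. W. Nowak, {\em On property (T) for $\Aut(F_n)$ and $\SL_n(\Z)$}, Ann. of Math. {\bf 193} (2021), 539--562.

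\bibitem{Kas} M. Kassabov, {\em Universal lattices and unbounded rank expanders}, Invent. Math. {\bf 170} (2007), 297--326.

\bibitem{KN} M. Kassabov and N. Nikolov, {\em Cartesian products as profinite completions}, Int. Math. Res. Not. (2006), arXiv:math/0602446.

\bibitem{KS} S. Kionke and E. Schesler, {\em Amenability and profinite completions of finitely generated groups}, arXiv:2106.08742.

\bibitem{LL} M. Larsen and A. Lubotzky, {\em Representation varieties of Fuchsian groups}, in From Fourier Analysis and Number Theory to Radon Transforms and Geometry, Springer, 2013.

\bibitem{Lu} W. L\"uck, {\em Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

\bibitem{LO} W. L\"uck and D. Osin, {\em Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. {\bf 3} (2011), 153--160.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, {\em Combinatorial Group Theory}, Springer, 1977.

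\bibitem{Nori} M. V. Nori, {\em On subgroups of $\GL_n(\F_p)$}, Invent. Math. {\bf 88} (1987), 257--275.

\bibitem{Os} D. Osin, {\em Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. {\bf 368} (2016), 851--888.

\bibitem{PT} J. Peterson and A. Thom, {\em Group cocycles and the ring of affiliated operators}, Invent. Math. {\bf 185} (2011), 561--592.

\bibitem{Th} R. C. Thompson, {\em Commutators in the special and general linear groups}, Trans. Amer. Math. Soc. {\bf 101} (1961), 16--33.

\bibitem{Wat} Y. Watatani, {\em Property T of Kazhdan implies property FA of Serre}, Math. Japon. {\bf 27} (1982), 97--103.

\bibitem{Wei} B. Weisfeiler, {\em Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. {\bf 120} (1984), 271--315.

\bibitem{Wise} D. T. Wise, {\em Cubulating small cancellation groups}, Geom. Funct. Anal. {\bf 14} (2004), 150--214.

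\end{thebibliography}

\end{document}
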